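# Derivation of the nonlinear Boltzmann equation from the N-body Schrödinger equation in the weak-coupling limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the N-body Schrödinger dynamics in the weak-coupling scaling converges, for a positive kinetic time, to the spatially inhomogeneous Boltzmann equation with the Born cross section. The particles are initially independent and may be far from equilibrium. Nothing is assumed about the state at positive times.

## 1. The result

Let $d\ge3$, and let $\phi$ be a real, even Schwartz function on $\mathbb R^d$ with $\int\phi=0$. Thus $\hat\phi(p)=\int e^{-ip\cdot x}\phi\,dx=O(|p|^2)$. Fix $0<\alpha<1$ and put
$$H_N=-\frac{\varepsilon^2}{2}\sum_{j=1}^N\Delta_{x_j}+\lambda\sum_{i<j}\phi\Big(\frac{x_i-x_j}{\varepsilon}\Big),\qquad \lambda=\varepsilon^\alpha,\quad N=\varepsilon^{1-d}\lambda^{-2}.$$
The standard weak-coupling scaling is $\alpha=\frac12$, $N=\varepsilon^{-d}$.

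Let $P=-i\varepsilon\nabla$. The Wigner transform $f$ of a density operator $\gamma$ is defined by
$$\tilde f(\xi,y):=\int e^{i(\xi\cdot x+y\cdot v)}f\,dx\,dv=\operatorname{Tr}\gamma\,e^{i(\xi\cdot x+y\cdot P)}.$$
The expected limit is $\partial_tf+v\cdot\nabla_xf=Q(f,f)$, where
$$Q(f,f)(v)=(2\pi)^{1-d}\!\int|\hat\phi(p)|^2\,\delta\big(p\cdot(v-v_*+p)\big)\big[f(v+p)f(v_*-p)-f(v)f(v_*)\big]\,dp\,dv_*.\tag{1.1}$$
The total collision rate is bounded, so $Q$ is a bounded bilinear map on $L^1(\mathbb R^d_v;L^1\cap C_0(\mathbb R^d_x))$. Free transport is isometric on this space. Hence there is a unique local mild solution $f(t)$, given by its convergent Duhamel series.

**Theorem 1.** Let $\gamma_N$ be density operators on $L^2(\mathbb R^d)$ whose Wigner transforms $f_{0,N}$ converge to $f_0$ in Schwartz space. Let $f_N^{(j)}(t)$ be the Wigner transform of the $j$-particle marginal of
$$e^{-itH_N/\varepsilon}\,\gamma_N^{\otimes N}\,e^{itH_N/\varepsilon}.$$
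There is $T=T(d,\alpha,\phi,f_0)>0$ such that, for all $j,\xi,y$,
$$\lim_{N\to\infty}\ \sup_{0\le t\le T}\Big|\tilde f_N^{(j)}(t,\xi,y)-\prod_{i=1}^j\tilde f(t,\xi_i,y_i)\Big|=0,$$
where $f$ solves the Boltzmann equation with datum $f_0$. In particular, $f_N^{(j)}(t)\to f(t)^{\otimes j}$ as tempered distributions.

Every Schwartz probability density $f_0$ occurs. Its coherent-state (Toeplitz) quantization has Wigner transform $e^{\varepsilon\Delta_{x,v}/4}f_0$.

### Previous results

- Benedetto, Castella, Esposito and Pulvirenti studied this problem for $\alpha=\frac12$. They proved convergence of a subseries of the perturbation expansion [3]. For zero-mean potentials they then proved convergence term by term [4]. The full sum remained uncontrolled.
- Chen and Holmer [8] obtain (1.1) for $d=3$, $\alpha=\frac12$, on any interval where the evolved Wigner marginals are nonnegative and satisfy a regularity bound uniformly in $N$. The derivations of Erdős–Salmhofer–Yau [11] and Chen–Guo [7] also make assumptions on the evolved state.
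- Chen–Hott [6] and Cárdenas–Chen [5] derive collision terms in other scalings, at subkinetic times.
- Madsen, Nam, Spohn and Tran [16] reach short kinetic times for time correlations of lattice fermions at equilibrium, in $d\ge4$. See also the discussion in [15].

For classical particles and waves, the corresponding theorems are due to Lanford [14], Deng–Hani–Ma [10] and Deng–Hani [9].

### What is new

To my knowledge, Theorem 1 is the first unconditional derivation of a nonlinear Boltzmann equation from a many-body quantum Hamiltonian on the kinetic time scale. Like Lanford's theorem, it holds for a short kinetic time. As in [3, 4], the data obey Maxwell–Boltzmann statistics. Bose and Fermi statistics are not treated.

The proof has two main parts. Proposition 2 shows that bounds on finitely many connected Feynman diagrams control the *exact* dynamics. Proposition 3 proves those bounds without factorial loss.

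Several ideas are borrowed. Truncation combined with unitarity appears in [12]. Stationary-phase estimates of the amplitudes appear in [4]. Stability around a truncated expansion, and the separate treatment of ladder diagrams, follow the spirit of [9]. Section 3 uses the Polchinski equation and Föllmer's drift [1, 13].

## 2. Two propositions

Let $\mathfrak h$ be a separable Hilbert space, and let $w\in\mathfrak h$ with $|w|^2=N$. Let $V(s)$, $0\le s\le\tau$, be strongly continuous self-adjoint operators on $\mathfrak h\otimes\mathfrak h$, commuting with the flip, with $\|V(s)\|\le1$. On the bosonic Fock space, let
$$i\partial_s\Psi^\zeta=\zeta\,\mathbb H(s)\Psi^\zeta,\qquad \mathbb H(s)=\sum_{i<j}V_{ij}(s),\qquad\zeta\in\mathbb R,$$
starting from the coherent state of $w$. Write $\Psi=\Psi^1$. Let $\rho^{(j)}(s)$ be its reduced density matrices, of trace $N^j$. Let $\rho_n^{(j)}(s)$ be the coefficient of $\zeta^n$ in the formal Dyson expansion of those of $\Psi^\zeta$.

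A **diagram** $\Gamma$ of order $n$ has vertices $1,\dots,n$, each with a first and a second *slot*. The $2n$ slots are partitioned into $m$ nonempty ordered lists, called *strands*, subject to two rules:

- **(D1)** The two slots of a vertex lie on different strands.
- **(D2)** Some total order $\prec$ of the vertices induces the order on every strand.

Strands represent particles and vertices represent interactions. Let $G_\Gamma$ be the multigraph whose nodes are the strands and whose *links* are the vertices. We call $\Gamma$ connected if $G_\Gamma$ is. Define
$$\mathcal A_\Gamma(s)=\Big\langle w^{\otimes m},\prod_vV_v(s_v)\,w^{\otimes m}\Big\rangle,\qquad b_n=\frac1{n!}\sum_{\Gamma\text{ connected}}\int_{[0,\tau]^n}|\mathcal A_\Gamma(s)|\,ds.$$
Here $V_v$ acts on the two strands through $v$, and the factors are applied in the order $\prec$. The result does not depend on the choice of $\prec$.

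**Proposition 2.** There are absolute constants $\delta>0$ and $M_0$ with the following property. Let $M\ge M_0$ be an integer and $\Lambda=e^M$. Suppose that $N,\tau\le\Lambda$ and that $b_n<\Lambda\delta^n$ for $1\le n\le M^6$. Then, for $j=1,2$ and $s\le\tau$,
$$\Big\|\rho^{(j)}(s)-\sum_{n=0}^M\rho^{(j)}_n(s)\Big\|_1\le\Lambda^{-1}.$$

In our application, $\mathfrak h=L^2(\mathbb R^d)\otimes L^2(\mathbb R^d)$ and $w=\sqrt N\psi$, where $\psi$ is the kernel of $\gamma_N^{1/2}$. All operators act on the first factor only. With $q=x/\varepsilon$, we take
$$V(s)=\lambda\,\phi\big(q_1-q_2+s(P_1-P_2)\big),\qquad\tau=T/\varepsilon.\tag{2.1}$$
Normalize the $N$-particle component of $\Psi(t/\varepsilon)$ and trace out the second factors. This gives the state of Theorem 1 in the interaction picture. In that picture, the observables of the theorem are products of
$$O=e^{i(\varepsilon\xi_0\cdot q+(y_0+t\xi_0)\cdot P)}.\tag{2.2}$$

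**Proposition 3.** In the setting (2.1), there is $C=C(d,\alpha,\phi,f_0)$ such that, for fixed $T\le1$ and all small $\varepsilon$,
$$b_n\le N(C\sqrt T)^n\qquad\text{for }1\le n\le(\log\tau)^7.$$
The same bound holds, with an extra factor $C_O$ depending on $\xi_0,y_0$, if $O$ or $O^*$ is inserted at an arbitrary place on at most two strands of each diagram.

Sections 3 and 4 are independent, and their notation is local.

## 3. Proof of Proposition 2

We approximate $\Psi$ in norm by the exponential of its truncated connected expansion, multiplied by a cutoff. The main task is to show that the cutoff is almost never active.

Put $\kappa=e^{-100}$ and $\delta=\kappa/100$, so that $\kappa^M=\Lambda^{-100}$. Constants in this section are absolute, and $|\cdot|$ is the Hilbert–Schmidt norm of a tensor.

We may assume $\dim\mathfrak h<\infty$. Indeed, compress $V$ by finite-rank projections that fix $w$ and increase to the identity. Then $b_n$, $\rho^{(j)}$ and $\rho_n^{(j)}$ converge by dominated convergence, the last two in trace norm.

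### Step 1. Networks

Realize Fock space as the holomorphic functions of $z$ that are square integrable for the standard complex Gaussian measure. Use the shifted representation
$$a_i=w_i+\partial_i,\qquad a_i^*=\bar w_i+z_i.$$
Then $\Psi(0)=1$. Wick's rule and the exponential formula give $\Psi^\zeta=\exp\sum_{n\ge1}\zeta^nK_n$ as a formal series, where
$$K_n(s,z)=\frac{(-i)^n}{2^nn!}\int_{[0,s]^n}\sum_\Gamma\Big\langle(w+\bar z)^{\otimes m},\prod_vV_v(s_v)\,w^{\otimes m}\Big\rangle\,ds_1\cdots ds_n.\tag{3.1}$$
The sum is over connected diagrams whose strands are ordered by increasing time. In particular, $\deg K_n\le n+1$.

Put $K=\sum_{n\le M}K_n$, and let $\mathbf a^j=(a_{i_1}\cdots a_{i_j})$. Then $\mathbf a^je^K=J^{(j)}e^K$, with
$$J^{(1)}=w+\partial K,\qquad J^{(2)}=J^{(1)}\otimes J^{(1)}+\partial^2K.$$
Give $K_n$ order $n$ and $w$ order $0$. Let $J^{(2)}_{<M}$ be the part of $J^{(2)}$ of order less than $M$. The Schrödinger equation, order by order, gives
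$$i\partial_sK=\tfrac12\sum_{i,j}a_i^*a_j^*\,\big(VJ^{(2)}_{<M}\big)_{ij}.\tag{3.2}$$

Use real coordinates $x$ in which the Gaussian measure is standard. Write
$$F_n=K_n+\bar K_n=\sum_kF_{n,k}[x^{\otimes k}],\qquad F=\sum_{n\le M}F_n.$$
The tensors $F_{n,k}$ are symmetric. They are traceless because $F_n$ is harmonic.

A *network* consists of $r$ labelled nodes, each carrying some $F_{n,k}$ with $k$ numbered legs, and a perfect matching of the legs. Its value is the full contraction, and its order is the sum of the $n$'s. Since $k\le2n$, the number of edges is at most the order. We claim that
$$\sum_r\frac1{r!}\sum_{\substack{\text{connected networks of order }n\\ \text{with }r\text{ nodes}}}|\text{value}|\le b_n.\tag{3.3}$$

To see this, expand each node by (3.1) or its conjugate, and give its vertices the sign $+$ or $-$ accordingly. An edge contracts $z$ with $\bar z$. It therefore glues a $+$ strand to a reversed $-$ strand. The result is a connected diagram: for (D2), list the $+$ vertices by increasing time and then the $-$ vertices by decreasing time.

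The signed diagram determines the nodes and the gluing. After all vertices are labelled jointly, each signed diagram has weight at most $2^{-n}/n!$. There are $2^n$ choices of signs, which proves (3.3).

### Step 2. A cutoff and a change of measure

Fix $s$. For $0\le u\le1$, define polynomials $W_n(u,x)$ by the formal identity
$$W^\zeta=\sum_n\zeta^nW_n=\log\Big(e^{(1-u)\Delta/2}\exp\sum_n\zeta^nF_n\Big).$$
Then $W_n(1,\cdot)=F_n$ and $\partial_uW^\zeta+\frac12\Delta W^\zeta+\frac12|\nabla W^\zeta|^2=0$. Also $W_n(0,0)=0$, because $\|\Psi^\zeta\|=1$.

The polynomial $W_n$ is a sum, with weights $1/r!$, over connected networks of order $n$ with a *partial* matching. Each edge carries a factor $1-u$, and the free legs are contracted with $x$. Call these objects *blocks*. Connectedness gives $\deg W_n\le n+1$.

For $W=\sum_{n\le M}W_n$ we have
$$\partial_uW+\tfrac12\Delta W+\tfrac12|\nabla W|^2=R:=\tfrac12\sum_{a,b\le M,\ a+b>M}\nabla W_a\cdot\nabla W_b.$$

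Let $Z(u)$ be a standard Brownian motion. We regard Fock vectors as functions of $Z(1)$, and hence as elements of $L^2$ of Wiener space. Let $\|\cdot\|_*$ be the norm of $L^2([0,1],du+\delta_1)$. Define
$$U(Z)=\Lambda^{-3}\sum_{a\le M}\sum_{j=1,2}\kappa^{-2a}\big\|\nabla^jW_a(u,Z(u))\big\|_*^2,\qquad\chi=\theta(U).$$
Here $0\le\theta\le1$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

On $\{U\le2\}$,
$$\|\nabla^jW_a\|_*\le\Lambda^2\kappa^a\quad(j=1,2),\qquad\int_0^1|R|\,du\le\Lambda^{-95}.\tag{3.4}$$
Itô's formula gives
$$F(Z(1))=\int_0^1\nabla W\cdot dZ-\frac12\int_0^1|\nabla W|^2\,du+\int_0^1R\,du.$$
Let $Y$ solve
$$Y(u)=Z(u)+\int_0^u\nabla W(u',Y(u'))\,du',\tag{3.5}$$
and put $U(Y)=\infty$ if $Y$ explodes. Apply Girsanov's theorem up to the exit time from a ball, and let the radius grow. For every nonnegative or bounded path functional $h$, this gives
$$\mathbb E\big[1_{U(Z)\le2}\,h(Z)\,|e^{K}|^2\big]=\mathbb E\big[1_{U(Y)\le2}\,h(Y)\,(1+O(\Lambda^{-95}))\big].\tag{3.6}$$

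### Step 3. The cutoff is almost never active

Let $X^\zeta=Z+\sum_{n=1}^M\zeta^nX_n$ solve (3.5), with $W^\zeta$ in place of $W$, modulo $\zeta^{M+1}$. This determines the $X_n$ recursively. Put $X=X^1$. For $a\le M$ and $j\ge1$, write
$$\zeta^a\,\nabla^jW_a(u,X^\zeta(u))=\sum_n\zeta^nE_{a,j,n}(u).$$
Only $j\le M+1$ and $a\le n\le M^2+2M$ occur. With $p=M^3$, we claim that
$$\mathbb E|E_{a,j,n}(u)|^{2p}\le j!^{\,p}(2pn)^{2p}\Lambda^p(8\delta)^{2pn},\qquad\mathbb E\operatorname{Tr}E_{a,2,n}(u)^{2p}\le4p\,\Lambda(4\delta)^{2pn}.\tag{3.7}$$

Iterating the equation for $X^\zeta$ expands $E_{a,j,n}$ into rooted trees of blocks. The root block has $j$ ordered open legs. Every other free leg of a block is either contracted with $Z$ or joined to a neighbouring block of the tree.

Take $2p$ copies, contract their open legs as prescribed in (3.7), and pair the $Z$'s by Wick's theorem. We obtain networks of order $2pn\le M^6$. Their edges are of four kinds: block edges, tree edges, Wick pairs, and contractions of open legs. Each term carries a scalar factor in $[0,1]$, because all times and covariances lie in $[0,1]$. Labelling all nodes jointly turns the product of the block weights into $1/r!$.

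A given labelled network arises in a limited number of ways. There are at most $4^{2pn}$ assignments of kinds to its edges, and these determine the blocks and the trees.

- In the first estimate, it remains to list the $2p$ root blocks and to order the open legs. This gives at most $(2pn)^{2p}j!^{\,p}$ choices. The network has at most $p$ components. By (3.3), such networks have total weight at most $\Lambda^p(2\delta)^{2pn}$.
- In the second estimate, the open-leg contractions form one cycle through the root blocks. Its starting point and direction give $4p$ choices. The network is connected, so (3.3) gives the factor $\Lambda\delta^{2pn}$.

This proves (3.7).

By Jensen's and Markov's inequalities and a union bound, there is an event $\mathcal G$ with $\mathbb P(\mathcal G^c)\le e^{-M^3}$ on which, for all $a,j,n$,
$$\|E_{a,j,n}\|_*\le\Lambda\sqrt{j!}\,\kappa^n,\qquad\big\|\,\|E_{a,2,n}\|_{\rm op}\big\|_*\le\kappa^n.$$
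On $\mathcal G$, summation over $n$ and Taylor's formula give
$$\big\|\,\|\nabla^2W(u,X)\|_{\rm op}\big\|_*\le1,\qquad\Big\|\sup_{|h|\le1}|\nabla^jW_a(u,X+h)|\Big\|_*\le C\Lambda\kappa^a\quad(j=1,2,3).$$
Moreover, $X$ satisfies (3.5) up to an error of at most $\sum_a\sum_{n>M}\|E_{a,1,n}\|_*\le\Lambda^{-98}$.

As long as $|Y-X|\le\Lambda^{-1}$, Gronwall's inequality therefore gives $|Y-X|\le C\Lambda^{-98}$. By continuity this holds on all of $[0,1]$. Hence, on $\mathcal G$,
$$U(Y)\le1,\qquad|\nabla^jF(Y(1))-\nabla^jF(X(1))|\le\Lambda^{-90}\quad(j=1,2).\tag{3.8}$$

### Step 4. Derivatives of the cutoff

Let $\nabla\chi$ denote the gradient in $Z(1)$ with the independent bridge $Z(u)-uZ(1)$ held fixed. Call a tensor-valued holomorphic polynomial *moderate* if its degree is at most $CM$ and its coefficient tensors have norm at most $e^{CM^2}$. We claim that, for moderate $J$,
$$\big\|(|\nabla\chi|+|\partial_s\chi|)\,|J|\,e^K\big\|_{L^2}\le e^{-cM^3}.\tag{3.9}$$

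By (3.1), the coefficients of $K_n$ and $\partial_sK_n$ have norm at most $\Lambda^{Cn}$ for $n\le M$. A network without self-contractions is bounded by the product of the norms of its nodes, and self-contractions vanish. There are at most $e^{CM^2}$ networks of order at most $2M$.

Thus all positive-order derivatives of $W_a$ and $\partial_sW_a$, evaluated at $Z(u)$, have $L^2$ norm at most $e^{CM^2}$. The same holds for $J$ and its derivatives. By Gaussian hypercontractivity, such bounds hold in each fixed $L^q$. By Taylor's formula, they survive a supremum over shifts of the argument of size at most $\Lambda^2$.

On $\{U(Y)\le2\}$ we have $|Y-Z|\le\Lambda^2$, by (3.4). Derivatives of $\chi$ vanish where $U\le1$. So (3.6), (3.8) and Hölder's inequality bound the square of the left side of (3.9) by $e^{CM^2}\mathbb P(\mathcal G^c)^{1/2}$. This proves (3.9).

Similarly, $1_{U\le2}\,e^K$ times any polynomial is square integrable. This justifies the differentiations and integrations by parts below.

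### Step 5. Norm approximation

Put $\Xi=\chi e^K$. Let $\Phi$ be a Fock vector in the domain of all powers of the number operator $\mathcal N$, and let $J$ be a holomorphic polynomial. Gaussian integration by parts in $Z(1)$ gives
$$\begin{aligned}\langle a_i^*\Phi,\chi Je^K\rangle&=\langle\Phi,\chi\,a_i(Je^K)\rangle+\langle\Phi,(\partial_i\chi)Je^K\rangle,\\ \langle a_i\Phi,\chi Je^K\rangle&=\langle\Phi,\chi\,a_i^*(Je^K)\rangle-\langle\Phi,(\bar\partial_i\chi)Je^K\rangle.\end{aligned}\tag{3.10}$$

Apply the first identity twice to $\langle\mathbb H\Psi,\Xi\rangle$. Apply the second twice to $\langle\Psi,\chi\,\partial_se^K\rangle$, using (3.2). Each error term pairs an expression covered by (3.9) with a vector of norm at most $\|(\mathcal N+2)^2\Psi\|$. This norm is conserved and is at most $C\Lambda^2$. Therefore
$$\frac d{ds}\langle\Psi,\Xi\rangle=\frac i2\big\langle\mathbf a^2\Psi,\ \chi\,V\big(J^{(2)}-J^{(2)}_{<M}\big)e^K\big\rangle+O(e^{-cM^3}).$$

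On the support of $\chi$, (3.4) gives $|J^{(2)}-J^{(2)}_{<M}|\le\Lambda^{-95}$. Also $\|\mathbf a^2\Psi\|=N$, and (3.6) gives $\|\Xi\|^2\le1+C\Lambda^{-95}$. At $s=0$ we have $\Xi=\Psi=1$. Hence $|\langle\Psi,\Xi\rangle-1|\le C\Lambda^{-93}$ for $s\le\tau$, and
$$\|\Psi-\Xi\|\le\Lambda^{-45}.\tag{3.11}$$

### Step 6. Density matrices

Put $\Xi^{(j)}=\chi J^{(j)}e^K$. By (3.4) and (3.6)–(3.8), in trace norm,
$$\mathbb E\,|\Xi^{(j)}\rangle\langle\Xi^{(j)}|=\mathbb E\,|J^{(j)}(X(1))\rangle\langle J^{(j)}(X(1))|+O(\Lambda^{-80}).$$
Restore $\zeta$ in $K$ and $X$ on the right. By (3.7), the terms of order greater than $M$ contribute $O(\Lambda^{-80})$.

To identify the other terms, let $g$ be a polynomial. The formal series
$$h=e^{-W^\zeta}e^{(1-u)\Delta/2}\big(g\,|\Psi^\zeta|^2\big)$$
solves $\partial_uh+\frac12\Delta h+\nabla W^\zeta\cdot\nabla h=0$. Itô's formula, applied coefficientwise to $h(u,X^\zeta(u))$, gives
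$$\mathbb E\,g(X^\zeta(1))=\mathbb E\big[g(Z(1))\,|\Psi^\zeta|^2\big]\pmod{\zeta^{M+1}}.$$
Since $\rho^{(j)}=\mathbb E\,|\mathbf a^j\Psi\rangle\langle\mathbf a^j\Psi|$, we conclude that
$$\mathbb E\,|\Xi^{(j)}\rangle\langle\Xi^{(j)}|=\sum_{n\le M}\rho^{(j)}_n+O(\Lambda^{-80}).\tag{3.12}$$

Particle number is conserved, so $\operatorname{Tr}\rho_n^{(j)}=0$ for $n\ge1$. Thus $\|\Xi^{(j)}\|^2=N^j+O(\Lambda^{-80})$, while $\|\mathbf a^j\Psi\|^2=N^j$. By (3.9)–(3.11),
$$\langle\mathbf a^j\Psi,\Xi^{(j)}\rangle=\langle(\mathbf a^j)^*\mathbf a^j\Psi,\Xi\rangle+O(e^{-cM^3})=N^j+O(\Lambda^{-43}).$$
Hence $\|\Xi^{(j)}-\mathbf a^j\Psi\|\le\Lambda^{-21}$. Together with (3.12), this proves Proposition 2. ∎

## 4. Proof of Proposition 3

### 4.1. A bound for each diagram

The kernel of $\gamma_N$ in the spectral representation of $P$ satisfies
$$\gamma_N(k,k+\varepsilon\xi)=g(\xi,k):=\int e^{i\xi\cdot x}f_{0,N}(x,k+\varepsilon\xi/2)\,dx.$$
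The functions $g$ are bounded in Schwartz space.

Fix a connected diagram and expand each $\phi$ in plane waves. Strand $j$ starts with momentum $k_j$. Vertex $v$ adds $p_v$ to the momentum of its first strand and $-p_v$ to that of its second. If the incoming momenta at $v$ are $k',k''$, the energy changes by
$$\Omega_v=p_v\cdot(k'-k''+p_v).$$
Write the total momentum received by strand $j$ as $(\operatorname{div}p)_j=\varepsilon\xi_j$, so that $\sum_j\xi_j=0$.

Replace the $p_v$ on a spanning tree of $G_\Gamma$ by the variables $\xi_2,\dots,\xi_m$. The Jacobian is $\varepsilon^{d(m-1)}$. With
$$D=n-2(m-1),\qquad\mu=\lambda/\sqrt T,$$
we obtain $\mathcal A_\Gamma=NT^{n/2}\mu^D\tau^{1-m}I_\Gamma$, where
$$I_\Gamma(s)=\int e^{i\sum_vs_v\Omega_v}\prod_v\frac{\hat\phi(p_v)}{(2\pi)^d}\prod_jg(\xi_j,k_j)\ dk\,dp\,d\xi.\tag{4.1}$$
Here $dp$ runs over the links outside the tree. Put
$$\omega(\Gamma)=\mu^D\tau^{1-m}\int_{[0,\tau]^n}|I_\Gamma|\,ds.$$
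We must show that $\sum_\Gamma\omega(\Gamma)\le C^nn!$.

An inserted operator (2.2) can be commuted to the start of its strand. This produces a phase linear in $p$ and independent of $k$. It also translates and modulates that strand's $g$ by bounded amounts. All estimates below allow such phases, so the insertions cost only a factor $C_O$.

For a set $S$ of links, let $c(S)$ be the number of components of $G_\Gamma-S$. On the space of *scalar* momenta
$$\mathcal Z_S=\{(p,k)\in\mathbb R^n\times\mathbb R^m:\ \operatorname{div}p=0,\ p_v=0\text{ for }v\in S\},$$
consider the quadratic forms $A=\sum p_v^2+\sum k_j^2$ and $B_s=\sum s_v\Omega_v$. As coordinates, use $k$ and the $p_v$ outside a spanning forest of $G_\Gamma-S$. Put
$$\Delta_S(s)=|\det(A-iB_s)|.$$
This does not depend on the forest, since the coordinate changes are unimodular. It does not depend on the times in $S$ either.

**Lemma 4.** We have $\Delta_S\ge1$ and $|I_\Gamma|\le C^n\Delta_\emptyset^{-3/2}$. Moreover,
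$$\int_{[0,\tau]^{n-|S|}}\Delta_S^{-5/4}\prod_{v\notin S}ds_v\le C^n\tau^{m-c(S)},\tag{4.2}$$
$$\omega(\Gamma)\le C^n\mu^D\,\tau^{2+|S|-2c(S)}.\tag{4.3}$$

*Proof.* Build the spanning forest greedily, examining the links in decreasing $\prec$ order. Let $v_1\prec\dots\prec v_\ell$ be the rejected links. Each of them precedes all other links of its fundamental cycle. Hence, on $\mathcal Z_S$,
$$\Omega_{v_a}=p_{v_a}^2+p_{v_a}L_a(k,p_{v_1},\dots,p_{v_{a-1}}),$$
with $L_a$ linear.

Perform Gaussian elimination on $A-iB_s$ in the order $p_{v_\ell},\dots,p_{v_1},k$. The property $\operatorname{Re}\langle x,(A-iB_s)x\rangle\ge|x|^2$ passes to Schur complements. So every pivot has real part at least $1$, and $\Delta_S\ge1$.

The pivot of $p_{v_a}$ has the form $z_a-is_{v_a}$, where $z_a$ is independent of $s_{v_1},\dots,s_{v_a}$. Integrate $s_{v_1},\dots,s_{v_\ell}$ over $\mathbb R$, in this order. Then integrate the $m-c(S)$ forest times. This gives (4.2).

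Now extend the forest to a spanning tree by $c(S)-1$ links of $S$. In (4.1), fix $\xi$ and the non-tree momenta in $S$. This fixes all $p_v$ with $v\in S$.

Let $K$ be a component of $G_\Gamma-S$. Translating all $k_j$, $j\in K$, by $h$ changes the phase by $h\cdot Y_K$, where
$$Y_K=\sum_{v\text{ leaving }K}\pm s_vp_v.$$
Integration by parts with $1-\Delta_h$ gains $\langle Y_K\rangle^{-2}$ for each $K$. It produces at most $C^n$ terms, with at most two derivatives on each $g$.

Every Schwartz function of $k$ is a superposition of the functions $e^{-|k-k_0|^2+iy\cdot k}$, with total mass bounded by a fixed Schwartz seminorm. Apply this to the differentiated $g(\xi_j,\cdot)$ and to $\hat\phi(p_v)$ for $v\notin S$. The remaining integral is Gaussian, and its modulus is at most $C^n\Delta_S^{-d/2}$, uniformly in centres and linear phases. Thus
$$|I_\Gamma|\le C^n\Delta_S^{-d/2}\int\prod_{j\ge2}\langle\xi_j\rangle^{-d-1}\prod_{v\in S}|\hat\phi(p_v)|\prod_K\langle Y_K\rangle^{-2}\,dp_S\,d\xi.$$
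Taking $S=\emptyset$ gives the stated pointwise bound.

For (4.3), root the tree of components and discard the root's factor. Integrate the times of the $c(S)-1$ tree links in $S$, from the root outwards, using
$$|\hat\phi(p)|\int_{\mathbb R}\langle sp+y\rangle^{-2}\,ds\le\pi|\hat\phi(p)|/|p|\le C.$$
The other times in $S$ give $\tau^{|S|-c(S)+1}$, and (4.2) handles the rest. ∎

For small $\varepsilon$ we have $\tau^{-1+c_0}\le\mu\le\tau^{-c_0}$, with $c_0=c_0(\alpha)>0$. Taking $S$ empty or full in (4.3) gives
$$\omega(\Gamma)\le C^n\min\{\mu^D,(\mu\tau)^D\}\le C^n\tau^{-c_0|D|}.\tag{4.4}$$

### 4.2. Clusters

We may assume $n\ge3$. Put
$$L=\log\tau,\qquad r=n/\log n,\qquad\Theta=e^{\sqrt L},$$
and recall that $\log n\le7\log L$.

There are at most $4^n(2n)!\le C^nn!\,n^n$ diagrams. We may therefore discard those for which we prove $\omega(\Gamma)\le C^nn^{-n}$. By (4.4), it suffices to show that at most $C^nn!$ diagrams remain.

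Using (4.4) and then (4.3), we discard all diagrams except those satisfying
$$\tau^{|D|}\le n^{Cn},\qquad 2c(S)-|S|\le Cr\quad\text{for every }S.\tag{4.5}$$

Close each strand into a directed cycle. This makes $\Gamma$ a connected directed graph with two incoming and two outgoing *lines* at each vertex. The space $\mathcal Z_\emptyset$ is its space of flows, that is, of divergence-free real functions $k_e$ on the lines. In these terms,
$$\Omega_v=\frac12\Big(\sum_{e\text{ out of }v}k_e^2-\sum_{e\text{ into }v}k_e^2\Big).\tag{4.6}$$
The form $A$ is comparable to $|k|^2=\sum k_e^2$ within a factor $n^C$.

Fix the times $s$. We group the vertices into *clusters*, starting from singletons. At level $R$ there are two moves:

1. Merge two clusters joined by a line, if they contain vertices whose times differ by at most $R$.
2. If exactly two lines join a cluster to the others, remove the cluster and splice these two lines into one.

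Each line of the surviving graph stands for a possibly empty piece of $\Gamma$ with one entrance and one exit. Let $H$ be the graph of surviving clusters, whose edges are the lines between distinct clusters.

Perform all possible moves at level $1$, then at level $\Theta$, then at level $\Theta^2$, and so on. The number of edges of $H$ starts at most at $2n$ and never increases. So there is a level $R\le\Theta^{2\log n}$ such that the next level would lower it by at most $r$. Stop at the end of level $R$.

Call an edge of $H$ *short* if move 1 applies to it at level $R\Theta$, and *long* otherwise. No short edge survives the next level. A move destroys at most twice as many edges as the amount by which it lowers their number. Hence there are at most $2r$ short edges.

The times within a cluster differ by at most $nR$. Let $n'$ be the total number of clusters, removed or not. Two sets of times give small contributions to $\omega(\Gamma)$.

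- The set where $n'\le n/2-r$ has volume at most $n^n(2n\Theta^{2\log n})^n\tau^{n/2-r}$. By (4.5) and $|I_\Gamma|\le C^n$, it contributes at most $n^{Cn}\Theta^{2n\log n}\tau^{-r}\le n^{-n}$.
- Suppose that more than $r$ eigenvalues of $B_s$, relative to $A$, exceed $\Theta^{1/2}$ in modulus. Then $\Delta_\emptyset^{-3/2}\le\Theta^{-r/8}\Delta_\emptyset^{-5/4}$. By (4.2), these times contribute at most $n^{Cn}\Theta^{-r/8}\le n^{-n}$.

We discard $\Gamma$ if these two sets cover $[0,\tau]^n$. For each remaining diagram, **fix times $s$ belonging to neither set**.

### 4.3. The graph H consists of few chains

Call two vertices of $H$ a *bubble* if they are joined by exactly two edges, which are long and oppositely directed.

**Lemma 5.** Apart from $O(r)$ exceptional vertices, every vertex of $H$ has degree four and belongs to two bubbles. The non-exceptional vertices form $O(r)$ paths, called chains.

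*Proof.* Let $H$ have $\nu$ vertices and $e_H$ edges. We may assume $\nu\ge3$. The graph is connected, and its degrees are even and at least four.

Choose one vertex in each cluster. Let $s'$ assign its time to the whole cluster. For an edge $e$ of $H$ from $e^-$ to $e^+$, put $t_e=s'_{e^+}-s'_{e^-}$. Long edges have $|t_e|>R\Theta$.

Lifting a basis of cycles gives a linear map $\iota$ from flows on $H$ to flows on $\Gamma$, of norm at most $n^C$. By (4.6), the $\Omega_v$ of a removed cluster sum to zero. Therefore
$$B_{s'}(\iota k,\iota k')=-\frac12\sum_{e\in H}t_ek_ek'_e.$$
Also $\|B_s-B_{s'}\|\le n^CR$.

By our choice of $s$, there is thus a space $\mathcal W$ of flows on $H$, of codimension at most $3r$, with two properties. Its elements vanish on short edges. For $k\in\mathcal W$, the orthogonal projection of $(t_ek_e)$ onto the flows has norm at most $n^CR\Theta^{1/2}|k|$.

The orthogonal complement of the flows consists of gradients. So there is a linear map $k\mapsto x\in\mathbb R^\nu$ on $\mathcal W$ such that, on long edges,
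$$k_e=\frac{x_{e^+}-x_{e^-}}{s'_{e^+}-s'_{e^-}}+O(\eta|k|),\qquad\eta=n^C\Theta^{-1/2}.\tag{4.7}$$
For small $\varepsilon$, $\eta$ is smaller than any prescribed negative power of $n$.

Call a vertex *regular* if it meets only long edges and it and all its neighbours have degree four. Let $\nu_i$ count the regular vertices lying in exactly $i$ bubbles. Among those lying in none, choose a set $I$ with pairwise distances at least three and $|I|\ge\nu_0/17$.

Suppose that $k\in\mathcal W$ and that $x$ vanishes outside $I$. For $v\in I$, let $u$ be a neighbour minimizing $|s'_u-s'_v|$. The numbers of edges $u\to v$ and $v\to u$ differ, because $v$ lies in no bubble and $\nu\ge3$. Also, $v$ is the only neighbour of $u$ in $I$.

Conservation of flow at $u$ and (4.7) now give $|x_v|/|s'_v-s'_u|=O(\eta|k|)$. By the choice of $u$, every $k_e$ is $O(\eta|k|)$, so $k=0$. Hence
$$e_H-\nu+1-3r\le\dim\mathcal W\le\nu-|I|.$$
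It follows that $\frac12\sum_v(\deg v-4)+|I|\le3r$. So $\nu_0=O(r)$, and there are $O(r)$ irregular vertices, of total degree $O(r)$.

Next, (4.7) shows that each $k\in\mathcal W$ has net flow $O(\eta|k|)$ through every bubble. Suppose there are $\beta$ bubbles, and that deleting their edges leaves $c$ components. The graph of these components and bubbles has a flow space of dimension $\beta-c+1$. These flows lift to $H$ with norm at most $n^C$, and no nonzero lift lies in $\mathcal W$. Hence $\beta-c+1\le3r$.

A regular vertex in exactly one bubble has two further distinct neighbours. Its component therefore has at least three vertices. Consequently
$$\beta\ge\nu_2+\nu_1/2,\qquad c\le\nu_2+\nu_1/3+O(r),$$
and $\nu_1=O(r)$.

Declare exceptional all vertices not counted by $\nu_2$, or one arbitrary vertex if there are none. Their total degree is $O(r)$. Every maximal path of the other vertices is attached to them, so there are $O(r)$ such paths. ∎

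### 4.4. Counting

**Lemma 6.** Only $O(r)$ clusters are singletons.

*Proof.* A removed singleton $\{v\}$ carried a loop when it was removed. By (D1), this loop leaves and re-enters the same slot. The strands through that slot or through the loop's piece are linked to the other strands only by $v$. So $v$ is a bridge of $G_\Gamma$.

A singleton in a chain has one incoming and one outgoing line on each side. Call it *turning* if each slot has both its lines on one side. Otherwise both strands pass through it, in opposite directions, and we call it *crossing*.

A chain has at most two crossing singletons. Suppose that $v_1,v_2,v_3$ are three of them, from left to right. By (D1), the strand leaving $v_1$ to the right cannot re-enter $v_1$ from the right. It therefore reaches $v_2$, and likewise $v_3$. In the same way, a strand visits $v_3,v_2,v_1$ in this cyclic order. These two cyclic orders contradict (D2).

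Now take two consecutive turning singletons of a chain. The part of $\Gamma$ between them, with their two inner slots, is a nonempty union of strands. It is linked to the other strands only by these two vertices.

Let $S$ consist of the turning singletons and the removed singletons. There are $O(r)$ chains, and deleting a bridge always adds a component. Hence $c(S)\ge|S|-O(r)$, and (4.5) gives $|S|=O(r)$. ∎

Since $n'>n/2-r$, we have $\sum_K(|K|-2)<2r$, where $K$ runs over the clusters. By Lemma 6, the clusters of size at least three contain $O(r)$ vertices in total. Let $E$ consist of these vertices and those in exceptional clusters. Then $|E|=O(r)$.

Order the vertices of $\Gamma-E$ cluster by cluster. First list the removed clusters in order of removal, and then the clusters of each chain from left to right. From any vertex, paths whose interior vertices are all earlier reach at most three later vertices. These are its partner in the cluster and the outer ends of two lines. Hence $\Gamma-E$ has treewidth at most three.

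A graph of treewidth at most three on $n$ labelled vertices is a subgraph of a 3-tree on those vertices. There are $\binom n3(3n-8)^{n-5}$ labelled 3-trees [2], each with $3n-6$ edges. So there are at most $C^nn!$ choices for $E$ and the simple graph underlying $\Gamma-E$.

Given these, the lines avoiding $E$ and the starting slots of the strands can be chosen in $C^n$ ways. The lines meeting $E$ can be chosen in $(2n)^{4|E|}\le C^n$ ways. Thus at most $C^nn!$ diagrams remain, and Proposition 3 follows. ∎

## 5. Proof of Theorem 1

Choose $T\le1$ so that $C\sqrt T\le\delta$ in Proposition 3 and the Duhamel series of $f$ converges on $[0,T]$. Take $M=\lceil\log(N+\tau)\rceil$. Then $M^6\le(\log\tau)^7$ for small $\varepsilon$, so Proposition 2 applies.

Let $O$ be as in (2.2), and evaluate all states at $s=t/\varepsilon$. Every argument below allows $t=t_N$ to converge in $[0,T]$. This gives the uniformity in time.

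### 5.1. Mean and variance

Put $o_n=\operatorname{Tr}O\rho_n^{(1)}$. As in the proof of (3.3), this is a sum of signed diagrams with weights of modulus $2^{-n}/n!$. The operator $O$ is inserted between the $+$ and $-$ parts of one strand. The components without an insertion sum to $\|\Psi^\zeta\|^2=1$, so only connected diagrams remain.

In the same way,
$$\operatorname{Tr}(O^*\otimes O)\rho_n^{(2)}=\sum_{a+b=n}\bar o_ao_b+o_n',$$
where $o_n'$ is a sum of connected diagrams with insertions on two strands. By Proposition 3,
$$|o_n|+|o'_n|\le C_O(n+1)^2N\delta^n\qquad(n\le M).\tag{5.1}$$

Let $\mathcal O=\sum_jO_j$ on Fock space. Since $O$ is unitary, $\|\mathcal O\Psi\|^2=N+\operatorname{Tr}(O^*\otimes O)\rho^{(2)}$. Proposition 2 and (5.1) give
$$\langle\mathcal O\rangle=\sum_{n\le M}o_n+O(\Lambda^{-1}),\qquad\|(\mathcal O-\langle\mathcal O\rangle)\Psi\|^2\le C_ON.\tag{5.2}$$

### 5.2. The limit of each coefficient

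For $\alpha=\frac12$, this step corresponds to the result of [4]. We include a proof. Fix $n\ge1$. The commutator form of the Dyson series gives
$$o_n=i^n\sum N^m\int_{0<s_n<\dots<s_1<t/\varepsilon}\operatorname{Tr}\gamma_N^{\otimes m}\big[V_{e_n}(s_n),\dots[V_{e_1}(s_1),O_1]\dots\big]\,ds.\tag{5.3}$$
The finite sum is over sequences of pairs in which each $e_a$ meets $\{1\}\cup e_1\cup\dots\cup e_{a-1}$. The particles $2,\dots,m$ are numbered in order of appearance. Expanding the commutators gives connected diagrams with one insertion.

*Only doubled trees survive.* By (4.4), terms with $D\ne0$ contribute $o(N)$. Suppose $D=0$, and fix a spanning tree of $G_\Gamma$. There are $m-1$ links outside it. For a tree link $e$, let $C_e$ be the set of non-tree links crossing its fundamental cut.

Integration by parts in each $k_j$ gives rapid decay in each $Y_{\{j\}}$. Summing these vectors over one side of each cut, we get
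$$|I_\Gamma|\le C_{n,O}\int\prod_{j\ge2}\langle\xi_j\rangle^{-d-1}\prod_v|\hat\phi(p_v)|\prod_e\langle s_ep_e+y_e\rangle^{-2}\,dp\,d\xi,\qquad y_e=\sum_{v\in C_e}\pm s_vp_v.$$
Here $p_e=-\sum_{v\in C_e}\pm p_v+O(\varepsilon|\xi|)$.

Put $s_v=\tau\sigma_v$ on the non-tree links, which cancels the factor $\tau^{1-m}$ in $\omega(\Gamma)$. Integration in $s_e$ produces the bounded factor
$$\pi\,|\hat\phi(p_e)|\,|p_e|^{-1}\langle y_e^\perp\rangle^{-1},$$
where $y_e^\perp$ is the part of $y_e$ orthogonal to $p_e$.

If $C_e$ is empty, then $p_e\to0$ and this factor tends to zero. If $|C_e|\ge2$, then $|y_e^\perp|\to\infty$ for almost every $(\sigma,p)$. By dominated convergence, $\omega(\Gamma)\to0$ unless every $|C_e|=1$.

In that case each of the $m-1$ non-tree links crosses exactly one fundamental cut. So $G_\Gamma$ is a tree with every link doubled.

*Doubled trees give the Boltzmann series.* In such a term, particle $j\ge2$ interacts twice with a particle $\pi(j)<j$. Write the two times as $\sigma_j/\varepsilon$ and $\sigma_j/\varepsilon-u_j$, with $u_j>0$. Write the two momentum transfers as $p_j+\varepsilon\eta_j$ and $-p_j$. The prefactor in $o_n/N$ becomes $(N\lambda^2\varepsilon^{d-1})^{m-1}=1$.

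The operators $\mathsf W(a,y)=e^{i(a\cdot q+y\cdot P)}$ satisfy
$$i[\mathsf W(a,y),\mathsf W(a',y')]=2\sin\Big(\frac{a\cdot y'-y\cdot a'}2\Big)\,\mathsf W(a+a',y+y').\tag{5.4}$$
So the integrand is a product of sines, factors $\hat\phi$, and factors $\tilde f_{0,N}(\xi_l,y_l)$.

Summed over $j$ and its descendants, the $\xi_l$ give $-\eta_j$ and the $y_l$ give $-\sigma_j\eta_j-u_jp_j$. The integrand is therefore dominated by the integrable function
$$C_{n,O}\prod_{j\ge2}|\hat\phi(p_j)|\,\langle\eta_j\rangle^{-d-1}\langle u_jp_j\rangle^{-2}.$$

Fix the variables, with $t>\sigma_2>\dots>\sigma_m>0$. For small $\varepsilon$, the two interactions of each pair are consecutive in (5.3). By (5.4), in the limit each pair acts on Fourier transforms as the operator
$$\widetilde{\mathcal CF}(\xi,y)=-4\int\frac{d\eta\,dp}{(2\pi)^{2d}}\int_0^\infty du\,|\hat\phi(p)|^2\sin\Big(\frac{p\cdot y}2\Big)\sin\Big(\frac{p\cdot y}2+u|p|^2\Big)\tilde F(\xi+\eta,y+up;-\eta,-up).$$
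Only the variables of particles $\pi(j)$ and $j$ are displayed. Between consecutive pairs, the frequencies evolve by free transport $\mathcal S$.

By the symmetry $(u,p)\mapsto(-u,-p)$, the last expression equals
$$\int\frac{d\eta\,dp}{(2\pi)^{2d}}\int_{\mathbb R}du\,|\hat\phi(p)|^2e^{iu|p|^2}(e^{ip\cdot y}-1)\,\tilde F(\xi+\eta,y+up;-\eta,-up).$$
For Schwartz $F$, Fourier inversion in $\eta$ and $u$ turns this into
$$(2\pi)^{1-d}\int|\hat\phi(p)|^2\,\delta\big(p\cdot(v-v_*+p)\big)\,e^{i\xi\cdot x}\big(e^{iy\cdot(v+p)}-e^{iy\cdot v}\big)F(x,v,x,v_*)\,dp\,dv_*\,dv\,dx.$$
This is the weak form of (1.1).

The operator $\mathcal C$ preserves Schwartz space. Indeed, it commutes with joint translations of the two velocities, its rate is bounded, and collisions conserve energy. The computation can therefore be iterated.

Thus $o_n/N\to0$ for odd $n$, and $o_{2(m-1)}/N\to\tilde f_m(t,\xi_0,y_0)$, where
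$$f_m(t)=\sum_\pi\int_{t>\sigma_2>\dots>\sigma_m>0}\mathcal S(t-\sigma_2)\,\mathcal C_{\pi(2),2}\,\mathcal S(\sigma_2-\sigma_3)\cdots\mathcal C_{\pi(m),m}\,\mathcal S(\sigma_m)f_0^{\otimes m}\,d\sigma.$$
The case $m=1$ is immediate. This $f_m$ is the term of degree $m$ in the Duhamel series of $f$, with its collision times ordered. By (5.1), (5.2) and dominated convergence,
$$N^{-1}\langle\mathcal O\rangle\longrightarrow\tilde f(t,\xi_0,y_0).\tag{5.5}$$

### 5.3. Fixed particle number

The $N$-particle component of $\Psi$ has squared norm $e^{-N}N^N/N!\ge cN^{-1/2}$. Let $\Psi_N$ be its normalization. Since $\mathcal O$ preserves particle number, (5.2) gives
$$\big\|N^{-1}(\mathcal O-\langle\mathcal O\rangle)\Psi_N\big\|^2\le C_ON^{-1/2}.$$
With (5.5), this shows that
$$\big\|\big(N^{-1}\mathcal O-\tilde f(t,\xi_0,y_0)\big)\Psi_N\big\|\longrightarrow0.$$

On the $N$-particle space, $\|N^{-1}\mathcal O\|\le1$. Hence the expectation of a product of $j$ such averages converges to $\prod_i\tilde f(t,\xi_i,y_i)$. By permutation symmetry, that expectation differs from $\tilde f_N^{(j)}(t,\xi,y)$ by $O(j^2/N)$.

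Finally, $|\tilde f_N^{(j)}|\le1$, so pointwise convergence implies convergence as tempered distributions. This proves Theorem 1. ∎
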